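# Stable Type I singularities of Yang–Mills flow on arbitrary manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be $Sp(N)$ with $N\ge2$, $SU(N)$ with $N\ge4$, or $SO(N)$ with $N\ge5$. Let $P$ be any $G$-bundle over any closed Riemannian manifold of dimension at least $5$, $6$ or $8$ respectively. We find a set of connections on $P$, open in $C^0$ and dense in $H^1$, whose Yang–Mills flows blow up in finite time at the Type I rate. Every tangent flow at a singular point is the product of Weinkove's soliton with a Euclidean space. We also prove that Weinkove's soliton on $\mathbb R^k$ is nonlinearly stable, without symmetry assumptions, for all $5\le k\le9$. The proofs rest on a computer-free proof of linear stability and on a Liouville theorem for ancient flows.

## 1. Introduction

Let $G$ be a compact connected Lie group with Lie algebra $\mathfrak g$, and let $P$ be a principal $G$-bundle over a Riemannian manifold $M^n$. The Yang–Mills flow is
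$$\partial_tA=-D_A^*F_A .$$
On closed manifolds it exists for all time if $n\le4$ [Ra, Wa]. For $n\ge5$ it can blow up at a finite time $T$ [Na, Gr]. The blow-up is of *Type I* if $(T-t)\sup|F|$ stays bounded.

Kelleher and Streets [KS] asked what a stable singularity looks like. Oliveira and Waldron [OW, §1.1] formulated the following expectation:

> "It is likely that for any bundle with nonabelian structure group over a manifold of dimension $n>4$, large open subsets of $\mathcal A_E$ necessarily develop Type-I singularities when evolved by (YM)."

### Previous results

The best previous results concern $M=\mathbb R^n$ and $G=SO(n)$.

* For $5\le n\le9$, Gastel [Ga] constructed equivariant shrinking solitons, and Weinkove [We] found an explicit one. For $n\ge10$ there are no equivariant ones [BW], and for $n\ge11$ there is equivariant blow-up that is not self-similar [BDG].
* Weinkove's soliton is nonlinearly stable under *equivariant* perturbations. This is due to Donninger–Schörkhuber [DS] for $n=5$ and to Glogić–Schörkhuber [GS] for $5\le n\le9$.
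* Without symmetry, Kim and Lee [KL] proved stability up to a finite, undetermined codimension.
* Greilhuber and Wallauch [GW] recently proved *linear* stability without symmetry for $n=5$, with computer assistance.

To our knowledge, Type I blow-up had not been proved for an open subset of the space of all connections on any bundle.

### New results

Let $5\le k\le9$. Call an embedding $\iota:\mathfrak{so}(k)\to\mathfrak g$ **admissible** if the complexified orthogonal complement of its image is a sum of trivial and (half-)spin representations of $\mathfrak{so}(k)$. The identity of $\mathfrak{so}(k)$ is admissible. More generally, an admissible embedding exists whenever $\mathfrak g$ has a simple factor in the following table.

| Factor | $k$ | Embedding |
|---|---|---|
| $\mathfrak{sp}(N)$, $N\ge2$ | 5 | $\mathfrak{so}(5)=\mathfrak{sp}(2)\subset\mathfrak{sp}(N)$ |
| $\mathfrak{su}(N)$, $N\ge4$ | 6 | $\mathfrak{so}(6)=\mathfrak{su}(4)\subset\mathfrak{su}(N)$ |
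| $\mathfrak{so}(7)$ | 7 | identity |
| $\mathfrak{so}(N)$, $N\ge8$ | 8 | triality, followed by $\mathfrak{so}(8)\subset\mathfrak{so}(N)$ |
| $\mathfrak f_4$ | 9 | $\mathfrak f_4=\mathfrak{so}(9)\oplus\mathbb R^{16}$ |

Fix an admissible $\iota$ and a dimension $n=k+d\ge k$. For $x=(y,z)\in\mathbb R^k\times\mathbb R^d$ put
$$W_\lambda=\frac{\iota(y\,dy^{T}-dy\,y^{T})}{a|y|^2+b\lambda^2},\qquad a=\sqrt{\frac{k-2}{8}},\qquad b=3(k-2)-2a(k+2)>0 .$$
Then $t\mapsto W_{\sqrt{-t}}$ solves the flow. For $d=0$ it is Weinkove's solution. Write $W=W_1$ and $\kappa=\max|F_W|$. A **cylinder of scale $\lambda$** is the image of $W_\lambda$ under a Euclidean isometry.

**Definition.** A flow has *Weinkove blow-up* if its maximal time $T$ is finite and the following two conditions hold.

1. $(T-t)\sup_M|F_{A(t)}|\to\kappa$ as $t\to T$.
2. For all sequences $x_i\in M$ and $t_i\to T$, the connections $A(t_i)$, magnified by $(T-t_i)^{-1/2}$ about $x_i$, subconverge locally smoothly modulo gauge. The limit is flat or is a cylinder of scale at least $1$.

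**Theorem A.** *Let $M$ be any closed Riemannian manifold of dimension $n\ge k$, and $P$ any principal $G$-bundle over $M$. Let $\mathcal U$ be the set of smooth connections whose flow has Weinkove blow-up.*

1. *$\mathcal U$ is open in the $C^0$ topology on smooth connections, and $T$ is continuous on $\mathcal U$.*
2. *For every $\delta>0$ and $1\le q<n/2$, the set $\mathcal U\cap\{T<\delta\}$ is $W^{1,q}$-dense in the space of all connections. In particular it is $H^1$-dense.*
3. *For data in $\mathcal U$, every tangent flow at every singular point is $W_{\sqrt{-t}}$, up to gauge and orthogonal transformations.*

**Theorem B.** *There is $\varepsilon>0$ such that every connection $A_0\in C_b^\infty(\mathbb R^n)$ with $\|A_0-W\|_{L^\infty}<\varepsilon$ has Weinkove blow-up. If $n=k$, there is exactly one singular point $x_*$, and $A(t)$, magnified by $(T-t)^{-1/2}$ about $x_*$, converges locally smoothly to $W$ modulo gauge and orthogonal transformations.*

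Here $C_b^\infty$ means that all derivatives are bounded. No symmetry or decay is assumed. Both theorems follow from the next two.

**Theorem C (linear stability).** *Let $d=0$, and let $L$ be the linearized operator (2.4) at $W$. Its only nonnegative eigenvalues are $1$, with eigenform $y\lrcorner F$, and $\frac12$, with eigenspace $\{v\lrcorner F:v\in\mathbb R^k\}$.*

**Theorem D (Liouville theorem).** *Let $A$ be a flow on $\mathbb R^n\times(-\infty,-1]$ with $|F|\le K/|t|$. Suppose that for some $t_i\to-\infty$ the connections $A(t_i)$, rescaled by $|t_i|^{-1/2}$ about the origin, converge to $W$ modulo gauge. Then there is $T>-1$ such that $A(t)$ is gauge equivalent to a cylinder of scale $\sqrt{T-t}$ with a fixed axis.*

The case $k=5$, $\mathfrak g=\mathfrak{so}(5)$ of Theorem C is the main theorem of [GW]. Our proof is independent of theirs.

Theorem A confirms the Oliveira–Waldron expectation, in all dimensions $n\ge k$, for every compact simple Lie algebra except $\mathfrak{su}(2),\mathfrak{su}(3),\mathfrak g_2,\mathfrak e_6,\mathfrak e_7,\mathfrak e_8$. For $Sp(N)$, $N\ge 2$, and for $SO(5)$, this covers every dimension $n>4$. We do not treat the six remaining algebras or the dimensions $n<k$. For $n>k$ we do not claim that the axis of the tangent flow is unique.

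### Method

The strategy of deducing stability from a Liouville theorem comes from the semilinear heat equation [MZ, FMZ]. So does the idea of excluding a mode by moving the centre of rescaling. For that equation, cylinders over a nonconstant profile were studied under symmetry assumptions in [MRS]. We also use Simon's three-annulus argument [Si] and a second-order obstruction in the spirit of [CIM].

Our proof of Theorem D works with the gauge-covariant Jacobi fields obtained by contracting the curvature with vector fields. It needs no modulation parameters or approximate solutions.

## 2. Preliminaries

Fix an invariant inner product on $\mathfrak g$. Norms of forms are sums over increasing indices. We write $\nabla$ for the covariant derivative, $\Delta=\nabla_i\nabla_i$, and $D$ for the exterior covariant derivative.

We use two standard facts, valid on closed $M$ and for $C_b^\infty$ data on $\mathbb R^n$; see [DK, Ch. 6] and [We, §2].

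**(F1)** There is a unique maximal smooth solution, and its curvature is unbounded if $T<\infty$. A curvature bound on a backward parabolic ball gives scale-invariant interior bounds on every $\nabla^jF$. Initial bounds on the $\nabla^jF$ persist on bounded time intervals on which $F$ is bounded.

**(F2)** If $A(t)$ exists on $[0,t_1]$, $t_1>0$, and $A_i(0)\to A(0)$ uniformly, then $A_i$ exists on $[0,t_1]$ for large $i$. Modulo gauge, $A_i(t_1)\to A(t_1)$ uniformly with all derivatives.

For (F2), note that in DeTurck's gauge relative to $A(t)$ the difference $u$ solves
$$\partial_tu=\Delta u+(F+\mathrm{Ric})*u+u*\nabla u+u*u*u .$$
For small data this is solved by contraction in the norm $\sup(|u|+\sqrt t\,|\nabla u|)$, and parabolic smoothing applies.

Let $\mathcal Y$ be the set of smooth connections on $\mathbb R^n$ modulo gauge and $O(n)$. Represent its points in radial gauge ($x\lrcorner A=0$), and set
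$$\operatorname{dist}(A,A')=\min_{g\in G\times O(n)}\sum_j2^{-j}\min\big(1,\|A-gA'\|_{C^j(\{|x|\le j\})}\big).$$
A family of bounds $|\nabla^jF|\le K_j$, $j\ge0$, defines a compact subset of $\mathcal Y$. Convergence of connections is understood after gauge transformations and orthogonal changes of coordinates.

### Jacobi fields

For a flow on $\mathbb R^n$ put $J_v=v\lrcorner F$ for $v\in\mathbb R^n$, and $J_t=-D^*F$. Define
$$(\mathcal Hu)_j=\partial_tu_j-\Delta u_j-2[u_i,F_{ij}],\qquad N(u)_j=4[u_i,\nabla_iu_j]-2[u_i,\nabla_ju_i].$$
The Bianchi identity and $D^*J_t=0$ give $\mathcal HJ_v=\mathcal HJ_t=0$. Hence $\mathcal H(x\lrcorner F)=-2J_t$, and
$$\mathcal H\big((T-t)J_t-\tfrac12(x-x_0)\lrcorner F\big)=0. \tag{2.1}$$
The field in (2.1) vanishes exactly when the flow is self-similar about $(x_0,T)$. We also have
$$\mathcal H(\nabla_vJ_v)=N(J_v),\qquad \mathcal H(\partial_tJ_t)=N(J_t). \tag{2.2}$$
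To see this, apply $\nabla_v$ to $\mathcal Hu=0$ with $u=J_v$. Commuting with $\partial_t-\Delta$ produces $2[u_i,\nabla_iu_j]$, because the two terms containing $\nabla_iF_{iv}$ cancel. The identity $\nabla_vF=Du$ produces $2[u_i,\nabla_iu_j-\nabla_ju_i]$. The computation for $\partial_t$ is the same.

### Similarity variables

Let $\rho=e^{-|x|^2/4}$. Write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2_\rho$.

Let $B(\tau)$ be the pull-back of $A(-e^{-\tau})$ by $x\mapsto e^{-\tau/2}x$. We regard it as a connection on space-time and use a gauge in which its $d\tau$ component vanishes. With $F,J_v,J_t$ now computed from $B$,
$$\partial_\tau B=\phi:=J_t-\tfrac12x\lrcorner F,\qquad \frac{d}{d\tau}\tfrac12\|F\|^2=-\|\phi\|^2. \tag{2.3}$$
A *shrinker* is a connection with $\phi=0$. The operator $\mathcal H$ becomes $\partial_\tau-L$, where
$$(Lu)_j=\Delta u_j-\tfrac12\nabla_xu_j-\tfrac12u_j+2[u_i,F_{ij}]. \tag{2.4}$$
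A *Jacobi field* is a solution of $\partial_\tau u=Lu$ whose covariant derivatives of all orders grow at most polynomially in $x$, locally uniformly in $\tau$. When the $\nabla^jF$ are bounded, the forms
$$\phi,\qquad e^{\tau/2}J_v,\qquad e^\tau J_t$$
are Jacobi fields.

We use the standard Gaussian inequalities
$$\||x|u\|\le C(\|\nabla u\|+\|u\|),\qquad \int_1^\infty\!\Big(\int_1^rf\Big)^2r^{k-1}e^{-r^2/4}dr\le C\int_1^\infty\! f^2r^{k-1}e^{-r^2/4}dr. \tag{2.5}$$
If $F$ is bounded, $L$ is essentially self-adjoint on $C_c^\infty\subset L^2_\rho$. It has compact resolvent by the first inequality.

At a shrinker, the second variation of $\frac12\|F\|^2$ is
$$Q(u)=\int\Big(|Du|^2+\sum_{i,j}\langle F_{ij},[u_i,u_j]\rangle\Big)\rho .$$
It satisfies $Q(u+D\xi)=Q(u)$ for compactly supported $\xi$. If $D^*_\rho$ denotes the weighted adjoint, the Weitzenböck formula reads
$$-(Lu,u)=Q(u)+\|D_\rho^*u\|^2. \tag{2.6}$$

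## 3. Linear stability: proof of Theorem C

In this section $n=k$, $m=k-1\ge4$, $r=|x|$ and $s=\log r$. A dot denotes $\partial_s$. Put
$$w=1-\frac{r^2}{ar^2+b},\qquad \mu=r^{k-4}e^{-r^2/4}.$$
Direct calculation gives
$$\dot w=-2(1-w)\big(1-a(1-w)\big),\qquad (\mu\dot w)^{\cdot}=-(m-1)w(1-w^2)\mu. \tag{3.1}$$
Since $\frac12<a<1$, we have $|w|<1$ and $-1<\dot w<0$, and $w$ has exactly one zero $s_0$.

Use the frame $e_0=x/r,e_1,\dots,e_m$, and let $\theta^i$ be the corresponding coframe of the unit sphere $S^m$. In this frame $W^{i0}=w\theta^i$, and $W^{ij}$ is the Levi-Civita connection of $S^m$. In this section $\nabla$ denotes that connection. The curvature is
$$F^{i0}=\dot w\,ds\wedge\theta^i,\qquad F^{ij}=(1-w^2)\theta^i\wedge\theta^j. \tag{3.2}$$
We take norms in the metric $ds^2+g_{S^m}$. The measure in $Q$ is then $\mu\,ds\,d\mathrm{vol}_{S^m}$.

### 3.1 Reduction

The operator $L$ preserves the decomposition of $\mathfrak g$ into representations of $\mathfrak{so}(k)$, so we treat each summand separately. On a trivial summand $L\le-\frac12$. For the other summands, let $\mathcal V$ be the finite-dimensional span of the eigenforms with eigenvalue $\ge0$.

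Let $u\in\mathcal V$. In each case below we find a smooth $\xi$ on $\mathbb R^k\setminus\{0\}$ such that the tangential part of $\tilde u=u+D\xi$ satisfies certain linear conditions on each sphere. We then show that compactly supported forms satisfying these conditions have
$$Q=\int q(s)\,\mu\,ds,\qquad q\ge0. \tag{3.3}$$
Here $q$ is local in $s$, and $q\equiv0$ only for the zero form.

*This implies $u=0$.* Indeed, take cutoffs $f_j(s)$, equal to $1$ on an exhausting sequence of intervals, with $f_ju\to u$ in $H^1_\rho$. Applying (3.3) to $f_ju+D(f_j\xi)$ gives $Q(u)\ge\int q_{\tilde u}\,\mu\,ds$. By (2.6) and $(Lu,u)\ge0$, we get $\tilde u=0$ and $D_\rho^*u=0$. Integrating $u=-D\xi$ along rays and using (2.5) shows that $\xi$ is bounded near $0$ and lies in $H^1_\rho$. Thus $\|u\|^2=-(D^*_\rho u,\xi)=0$.

### 3.2 Spin summands

In any representation, let $T_i$ be the action of $e_ie_0^T-e_0e_i^T$. The tangential covariant derivative is $D_i=\nabla_i+wT_i$. For $u=\alpha\,ds+v_i\theta^i$, the integrand of $Q$ is
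$$\sum_i|\dot v_i-D_i\alpha|^2+\sum_{i<j}|D_iv_j-D_jv_i|^2+2\dot w\langle T_i\alpha,v_i\rangle-(1-w^2)\langle[T_i,T_j]v_i,v_j\rangle. \tag{3.4}$$

In a (half-)spin representation, $c_i=2T_i$ is Clifford multiplication on $S^m$. Hence $c_iD_i=\mathcal D-\frac m2w$, where $\mathcal D$ is the Dirac operator. The eigenvalues of $\mathcal D$ have modulus at least $m/2$ [Fr], and $|w|<1$. So $c_iD_i$ is invertible, and we can choose the gauge $c_iv_i=0$.

The third term of (3.4) then vanishes. Since $[T_i,T_j]=-\frac12(\delta_{ij}+c_jc_i)$, the last term equals $\frac12(1-w^2)|v|^2$. Thus $q\ge0$. If $q\equiv0$, then $v=0$ and $D_i\alpha=0$, so $\alpha=0$. Therefore $\mathcal V=0$.

### 3.3 The adjoint summand

Write $u^{i0}=\beta^ids+U^i$ and $u^{ij}=\gamma^{ij}ds+V^{ij}$, where $U^i=U^i_l\theta^l$ and $V^{ij}=V^{ij}_l\theta^l$. Regard $\beta$ and $\gamma$ as a 1-form and a 2-form on $S^m$. The mixed components of $Du$ are
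$$Z^i=\dot U^i-\nabla\beta^i+w\gamma^{ij}\theta^j,\qquad Z^{ij}=\dot V^{ij}-\nabla\gamma^{ij}-w(\beta^i\theta^j-\beta^j\theta^i).$$
Its tangential components are
$$X^i=d^\nabla U^i+wV^{ij}\wedge\theta^j,\qquad X^{ij}=d^\nabla V^{ij}-w(\theta^i\wedge U^j+U^i\wedge\theta^j).$$

Define a 1-form, a 2-form and a 3-form by
$$\vartheta_j=V^{ij}_i,\qquad \psi=\theta^i\wedge U^i,\qquad \chi=\sum_{i<j}\theta^i\wedge\theta^j\wedge V^{ij}.$$
Then $U^i_jU^j_i=|U|^2-|\psi|^2$ and $V^{ij}_lV^{jl}_i=|\chi|^2-|V|^2$. Computing $2\langle F,u\wedge u\rangle$ from (3.2), we find that the integrand of $Q$ is
$$\begin{aligned}&\sum_i\big(|Z^i|^2+|X^i|^2\big)+\sum_{i<j}\big(|Z^{ij}|^2+|X^{ij}|^2\big)-2\dot w\big(\langle\beta,\vartheta\rangle+\langle\gamma,\psi\rangle\big)\\&\qquad+(1-w^2)\big(|U|^2+|V|^2-(\operatorname{tr}U)^2-|\vartheta|^2-|\psi|^2-|\chi|^2\big).\end{aligned} \tag{3.5}$$

Let $\xi^{i0}=\zeta^i$ and $\xi^{ij}=\eta^{ij}$. Adding $D\xi$ changes $U^i$ by $\nabla\zeta^i-w\eta^{ij}\theta^j$, and $V^{ij}$ by $\nabla\eta^{ij}+w(\zeta^i\theta^j-\zeta^j\theta^i)$. Therefore
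$$\delta\operatorname{tr}U=-d^*\zeta,\qquad \delta\vartheta=-d^*\eta-(m-1)w\zeta,\qquad \delta\psi=-d\zeta-2w\eta,\qquad \delta\chi=d\eta. \tag{3.6}$$

The group $O(k)$ acts by pull-back and conjugation, preserving $W$ and $L$. We decompose $\mathcal V$ into irreducible $O(k)$-modules. Let $\mathcal P_l$ denote the module of spherical harmonics of degree $l$.

### 3.4 Modules not isomorphic to any $\mathcal P_l$

On such a module the functions $\operatorname{tr}U$ and $d^*\vartheta$ vanish, by Schur's lemma. Recall that on coclosed $p$-forms on $S^m$, $1\le p<m$, the lowest eigenvalue of $d^*d$ is $(p+1)(m-p)$ [IT].

Write the exact parts of $\psi$ and $\chi$ as $d\psi'$ and $d\chi'$, with $\psi',\chi'$ coclosed. Since $w^2<1$, there is a unique coclosed 1-form $\zeta'$ with
$$\big(d^*d-2(m-1)w^2\big)\zeta'=\vartheta-(m-1)w\psi'.$$
Take $\zeta=\psi'-2w\zeta'$ and $\eta=d\zeta'-\chi'$. By (3.6), we reach a gauge in which
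$$\operatorname{tr}U=0,\qquad\vartheta=0,\qquad d^*\psi=0,\qquad d^*\chi=0.$$

Now antisymmetrize the components of $Du$:
$$\theta^i\wedge X^i=-d\psi-2w\chi,\qquad \sum_{i<j}\theta^i\wedge\theta^j\wedge X^{ij}=d\chi,\qquad \sum_{i<j}\theta^i\wedge\theta^j\wedge Z^{ij}=\dot\chi-d\gamma.$$
Each component on the left is a sum of $3$, $6$ and $3$ terms respectively. Let $\gamma'$ be the coclosed part of $\gamma$. Exact and coclosed forms are orthogonal, so Cauchy–Schwarz and the eigenvalue bounds give, with integrals over $S^m$,
$$\int\sum|X^i|^2\ge(m-2)\int|\psi|^2,\qquad \int\sum|X^{ij}|^2\ge\tfrac23(m-3)\int|\chi|^2,\qquad \int\sum|Z^{ij}|^2\ge(m-2)\int|\gamma'|^2.$$
Also $\big|2\dot w\int\langle\gamma,\psi\rangle\big|\le\int(|\gamma'|^2+|\psi|^2)$. Since $m\ge4$, the integral $q$ of (3.5) over $S^m$ satisfies
$$q\ge\int(1-w^2)\big(|U|^2+|V|^2-\tfrac13|\chi|^2\big)+\tfrac23w^2|\chi|^2.$$
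This is nonnegative because $|\chi|^2\le3|V|^2$.

If $q\equiv0$, then $\chi$, $U$ and $V$ vanish. Then (3.4) gives $D_i\alpha=0$, so $\alpha$ commutes with all $F_{ij}$. These span $\mathfrak{so}(m)$, so $\alpha=0$. Hence no such module occurs in $\mathcal V$.

### 3.5 The modules $\mathcal P_l$

Restricted to $O(m)$, $\mathcal P_l$ is the sum of the traceless symmetric tensors of ranks $0,\dots,l$. Among these, ranks $0$ and $2$ occur once in $U$, rank $1$ occurs once in each of $\beta$ and $V$, and none occurs in $\gamma$. By Frobenius reciprocity, every equivariant map from $\mathcal P_l$ to forms sends $Y$ to
$$U^i=xY\theta^i+\hat x\nabla Y_i,\qquad V^{ij}=y(Y_j\theta^i-Y_i\theta^j),\qquad \beta=z\,dY,\qquad\gamma=0.$$
Here $Y_i=\nabla_iY$, and for the rest of this section $x,\hat x,y,z$ denote functions of $s$.

The gauge parameter $\zeta=c(s)\,dY$ adds $(c,-wc,\dot c)$ to $(\hat x,y,z)$. For $l\ge2$ we use it to set $\hat x=0$. For $l=1$ we have $\nabla Y_i=-Y\theta^i$, so $\hat x$ can be absorbed in $x$ and the gauge freedom remains.

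Let $l\ge1$ and $\nu=l(l+m-1)/m$, and normalize $\int Y^2=1$. Then $\int|\nabla Y|^2=m\nu$. By Bochner's formula, the traceless Hessian satisfies $\int|(\nabla^2Y)^\circ|^2=m(m-1)\nu(\nu-1)$. We have $\psi=\chi=0$, $\vartheta=(m-1)y\,dY$, and
$$Z^i=\dot xY\theta^i-z\nabla Y_i,\qquad Z^{ij}=(\dot y+wz)(Y_j\theta^i-Y_i\theta^j),\qquad X^i=(x-wy)\,dY\wedge\theta^i.$$
Finally $X^{ij}=-(\theta^i\wedge\Xi^j+\Xi^i\wedge\theta^j)$ with $\Xi=y\nabla^2Y+wxYg_{S^m}$. Diagonalizing $\Xi$ gives
$$\sum_{i<j}|X^{ij}|^2=(m-2)|\Xi^\circ|^2+\tfrac{2(m-1)}m(\operatorname{tr}\Xi)^2.$$
Substituting in (3.5),
$$\begin{aligned}\frac{q}{m(m-1)}={}&\frac{(\dot x+\nu z)^2}{m-1}+\nu(\dot y+wz)^2+\nu(\nu-1)z^2-2\nu\dot wyz\\&+\nu(x-wy)^2+2(wx-\nu y)^2+(m-2)\nu(\nu-2+w^2)y^2-(1-w^2)x^2.\end{aligned} \tag{3.7}$$

**Case $l\ge2$.** Here $\nu\ge2+2/m$, so $(m-2)(\nu-2)\ge1$. Using $|2\dot wyz|\le y^2+z^2$, we see that (3.7) is at least
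$$\nu(\nu-2)z^2+(\nu-1+3w^2)x^2-6\nu wxy+\nu(2\nu+3w^2)y^2.$$
The form in $(x,y)$ has determinant $\nu\big(2\nu(\nu-1)-3w^2+9w^4\big)>0$. So this expression is positive definite, and $\mathcal P_l$ does not occur in $\mathcal V$.

**Case $l=1$.** If $\mathcal P_1$ occurred twice, some nonzero equivariant map would have $y(s_0)=0$. Then $c=y/w$ is smooth, and we can choose the gauge $y=0$. Now (3.7) becomes
$$\frac{(\dot x+z)^2}{m-1}+w^2z^2+3w^2x^2.$$
By §3.1 the map is zero, a contradiction.

**Case $l=0$.** Only $x$ is present, and $Q=m\int\big(\dot x^2+(m-1)(3w^2-1)x^2\big)\mu\,ds$. If $\mathcal P_0$ occurred twice, we could arrange $x(s_0)=0$ and write $x=wc$. By (3.1), integration by parts gives
$$Q=m\int\big(w^2\dot c^2+2(m-1)w^4c^2\big)\mu\,ds.$$
Again §3.1 gives a contradiction.

Thus $\dim\mathcal V\le1+k$. The forms $J_t$ and $J_v$ are eigenforms with eigenvalues $1$ and $\frac12$, and by (3.2) they span a space of dimension $1+k$. This proves Theorem C. ∎

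**Remark.** Some hypothesis on $\iota$ is necessary. Suppose $\mathfrak g$ contains the vector representation, as it does for the standard inclusion $\mathfrak{so}(k)\subset\mathfrak{so}(k+1)$. For $\alpha=ze_0$ and $v_i=xe_i$, (3.4) equals
$$m\big((\dot x-wz)^2+2\dot wxz-(m-1)(1-w^2)x^2\big).$$
Take $x$ compactly supported and equal to $1$ near $s_0$. Take $z$ to be a large multiple of a sufficiently concentrated approximate delta function at $s_0$. Then $Q<0$, so the soliton has an additional unstable mode.

## 4. Jacobi fields near the cylinder

Now let $d\ge0$, and fix $K\ge\kappa$. By (F1), rescaled ancient flows with $|F|\le K/|t|$ take values in a compact set $\mathcal X=\{|\nabla^jF|\le K_j\text{ for all }j\}\subset\mathcal Y$. All rescaled flows in §§4–5 take values in $\mathcal X$.

Let $h=J_t=\frac12y\lrcorner F$ at $W$. On the $dz$-components, $L_W\le-\frac12$. On the $dy$-components, $L_W$ is the sum of the operator in Theorem C and $\Delta_z-\frac12z\cdot\nabla_z$. Expansion in Hermite polynomials gives the nonnegative spectrum.

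| Eigenvalue | Eigenforms ($1\le j\le k$, $1\le i\le d$) |
|---|---|
| $1$ | $h$ |
| $\frac12$ | $e_j\lrcorner F$ and $z_ih$ |
| $0$ | $z_i\,e_j\lrcorner F$ and $(\langle Sz,z\rangle-2\operatorname{tr}S)h$, with $S$ symmetric |

Let $E_\gamma$ be the span of the eigenforms with eigenvalue greater than $\gamma$.

**Lemma 4.1.** *Let rescaled flows $B_i$ converge on $[\tau_0,\tau_1]$ to a static flow. Let $u_i$ be Jacobi fields with $\|u_i(\tau_0)\|$ bounded. Then $\|u_i(\tau)\|\le e^{C(\tau-\tau_0)}\|u_i(\tau_0)\|$, and a subsequence converges on $(\tau_0,\tau_1]$ to a solution $u$ of the limiting equation. Every $\nabla^ju_i$ converges in $L^2_\rho$, locally uniformly in $\tau$. For $\tau\ge\tau_0+2$, we also have $u_i\to u$ in $L^2$ for every translate of the weight $\rho$.*

*Proof.* Commuting the equation with $\nabla^j$ produces terms of order at most $j$ with bounded coefficients. This uses $[\partial_\tau+\frac12\nabla_x,\nabla]=\operatorname{ad}J_t-\frac12\nabla$. Energy estimates give the stated bound, and also $\|\nabla^ju_i(\tau)\|\le C_j(\tau-\tau_0)^{-j/2}$. This yields local smooth convergence, and (2.5) controls the tails.

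By Kato's inequality and the maximum principle, $|u_i(\tau)|\le Ce^{2(\Delta-\frac12x\cdot\nabla)}|u_i(\tau-2)|$. Hypercontractivity [Ne] bounds the right side in $L^4_\rho$. A translate of $\rho$ divided by $\rho$ lies in every $L^p_\rho$, $p<\infty$. This controls the tails for the translated weight. ∎

**Lemma 4.2.** *Let $\gamma\notin\operatorname{spec}L_W$. If $B$ is sufficiently close to $W$ on $[\tau,\tau+2]$, then every Jacobi field satisfies*
$$\|u(\tau+1)\|\ge e^\gamma\|u(\tau)\|\quad\Longrightarrow\quad\|u(\tau+2)\|\ge e^\gamma\|u(\tau+1)\|.$$

*Proof.* Otherwise take a sequence of counterexamples, with $\tau=0$ and $\|u_i(1)\|=1$. Lemma 4.1 gives a limit $u$ on the static flow $W$. The function $f(\tau)=e^{-2\gamma\tau}\|u(\tau)\|^2$ satisfies $f(0+)\le1$, $f(1)=1$ and $f(2)\le1$. But the eigenfunction expansion shows that $f$ is strictly convex. ∎

**Lemma 4.3.** *Suppose $B(\tau)\to W$ in $\mathcal X$ as $\tau\to-\infty$, and $\gamma\notin\operatorname{spec}L_W$. Let $\mathcal J_\gamma$ be the space of Jacobi fields with $\|u(\tau)\|=o(e^{\gamma\tau})$ as $\tau\to-\infty$.*

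1. *For all sufficiently negative $\tau$, the map $u\mapsto u(\tau)$ is injective on $\mathcal J_\gamma$.*
2. *If $\tau_i\to-\infty$, $u_i\in\mathcal J_\gamma$ and $\|u_i(\tau_i)\|\le1$, then $u_i(\tau_i+\cdot)$ subconverges on $\mathbb R$ to a solution with values in $E_\gamma$.*
3. *$\dim\mathcal J_\gamma\le\dim E_\gamma$.*

*Proof.* Choose $\tau_*$ so that Lemma 4.2 applies on $(-\infty,\tau_*+1]$. Suppose $\|u(\tau+1)\|<e^\gamma\|u(\tau)\|$ for some $\tau\le\tau_*$. Then the same holds at $\tau-1,\tau-2,\dots$, so $u\notin\mathcal J_\gamma$. Hence every $u\in\mathcal J_\gamma$ satisfies
$$\|u(\tau-j)\|\le e^{-\gamma j}\|u(\tau)\|\qquad(\tau\le\tau_*,\ j\in\mathbb N).$$
With forward uniqueness this gives (1). With Lemma 4.1 it gives (2), since the bound on the limit excludes eigenvalues below $\gamma$. For (3), apply (2) to families that are orthonormal at time $\tau_i$. ∎

For a connection near $W$, consider the quadratic form $v\mapsto\|J_v\|^2$ on $\mathbb R^n$. It has $d$ small eigenvalues and $k$ eigenvalues bounded away from zero. Let $Z$ be the span of the eigenvectors for the small ones, and let $g\ge0$ be their sum. Write $\mathbb E$ for the average in $z$ with weight $e^{-|z|^2/4}$.

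**Lemma 4.4.** *Let rescaled flows $B_i$ converge to the static flow $W$. Suppose that at $\tau=0$ we have $Z=\{y=0\}$ and $\varepsilon_i:=g^{1/2}>0$. Suppose that for each $v\in Z$ the field $e^{\tau/2}J_v/\varepsilon_i$ converges near $\tau=0$, as in Lemma 4.1, to a solution with values in $E_{1/4}$. Then at $\tau=0$*
$$J_v/\varepsilon_i\to\omega_vh,\qquad \omega_v(z)=\langle p,v\rangle+\langle Hv,z\rangle,$$
*where $H$ is symmetric and $(p,H)\ne0$. Moreover, for a constant $c_0>0$,*
$$\big(\nabla_v(v\lrcorner D\phi),J_t\big)=\varepsilon_i^2\big(c_0\,\mathbb E\,\omega_v^2+o(1)\big)+O\big(\varepsilon_i\|\phi\|_{H^2_\rho}\big). \tag{4.1}$$

*Proof.* By the definition of $Z$, the form $J_v$ is orthogonal to $e_j\lrcorner F$ for $j\le k$. The table then shows that the limit has the stated form. It is nonzero by the normalization.

For $v,v'\in Z$, the Bianchi identity gives $\nabla_vJ_{v'}-\nabla_{v'}J_v=-D(J_v(v'))$. Since $h(v')=0$, the limit of this identity is $\partial_v\omega_{v'}=\partial_{v'}\omega_v$. So $H$ is symmetric.

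Put $K_v=\nabla_vJ_v$. By (2.2),
$$\partial_\tau K_v=(L-1)K_v+N(J_v),\qquad \partial_\tau J_t=(L-1)J_t.$$
Since $L$ is symmetric, we obtain the exact identity
$$(\partial_\tau K_v,J_t)-(K_v,\partial_\tau J_t)=(N(J_v),J_t).$$
On the left, $\partial_\tau B=\phi$ gives $\partial_\tau K_v=\nabla_v(v\lrcorner D\phi)+[\phi(v),J_v]$ and $\|\partial_\tau J_t\|\le C\|\phi\|_{H^2_\rho}$. Also $\|K_v\|=O(\varepsilon_i)$.

On the right, $N(\omega_vh)=\omega_v^2N(h)$, because $h$ has no $dz$-components. This gives (4.1) with $c_0=(N(h),h)$.

It remains to find the sign of $c_0$. Let $h_2=\partial_t^2W_{\sqrt{-t}}\big|_{t=-1}$. The second identity in (2.2) gives $(2-L_W)h_2=N(h)$. Pairing with $h$ gives $c_0=(h_2,h)$. The explicit formula for $W_\lambda$ shows that $h_2=2b(a|y|^2+b)^{-1}h$, so $c_0>0$. ∎

## 5. Rigidity and the Liouville theorem

**Proposition 5.1.** *The flat connection and $W$ are isolated among the shrinkers in $\mathcal X$.*

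*Proof.* A nonflat shrinker has an eigenform $J_v\ne0$ with eigenvalue $\frac12$. If such shrinkers converged to the flat connection, Lemma 4.1 would give the eigenvalue $\frac12$ there. But there $L\le-\frac12$.

Now let shrinkers $B_i$ converge to $W$. Rotate so that $Z=\{y=0\}$. If $\varepsilon_i>0$ along a subsequence, Lemmas 4.1 and 4.4 apply with $\phi=0$. Then (4.1) gives $\omega_v=0$ for all $v$, a contradiction. So $J_v=0$ for $v\in Z$, and $B_i$ is pulled back from $\mathbb R^k$. It remains to treat $d=0$.

Put $B_i$ in radial gauge, and set $u_i=B_i-W$ and $f_i=F_{B_i}-F_W$. Choose a constant gauge transformation minimizing the $L^2$ norm of $u_i$ on the unit ball. Then on that ball
$$u_i\perp[W,\xi]\quad\text{for all constant }\xi\in\mathfrak g. \tag{5.1}$$
Let $\delta_i=\|f_i\|+\sup_{|x|\le1}|f_i|$. In radial gauge,
$$u_i(x)=\int_0^1 s\,x\lrcorner f_i(sx)\,ds. \tag{5.2}$$
So it suffices to show that $\delta_i=0$ for large $i$. Suppose that $\delta_i>0$ along a subsequence.

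By (5.2), $|u_i|\le\delta_i$ on the unit ball. Outside it, $|u_i|\le\delta_i+\int_1^r|f_i|$ along each ray. Hence $\|u_i\|\le C\delta_i$ by (2.5). On any fixed ball about the origin we also get $\|u_i\|_{L^p}\le C(\delta_i+\|f_i\|_{L^p})$.

Subtract the equations $LJ_v=\frac12J_v$ for the two shrinkers. With $\nabla=\nabla^{B_i}$, this gives
$$\big(\Delta-\tfrac12\nabla_x\big)f_i=-\nabla_j[(u_i)_j,F_W]-[(u_i)_j,\nabla^W_jF_W]+f_i+F_{B_i}*f_i+F_W*f_i.$$
Pairing with $f_i$ and using $x\lrcorner u_i=0$ gives $\|\nabla f_i\|\le C\delta_i$. Hence $\||x|f_i\|\le C\delta_i$.

Interior $W^{1,p}$ estimates, the bound on $\|u_i\|_{L^p}$, and finitely many applications of Sobolev's inequality bound $f_i/\delta_i$ locally in a Hölder norm. Then (5.2) and Schauder estimates bound all derivatives locally.

So a subsequence of $u_i/\delta_i$ converges locally smoothly to some $u\in L^2_\rho$, and $f_i/\delta_i\to Du$ both locally smoothly and in $L^2_\rho$. In particular $u\ne0$. It solves the linearized shrinker equation $Lu+DD_\rho^*u=0$.

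Write $u=D\xi+u'$ with $\xi\in H^1_\rho$ and $D_\rho^*u'=0$. By gauge invariance, $D\xi$ solves the same linearized equation. Hence $Lu'=0$, and $u'=0$ by Theorem C. The radial gauge condition now gives $\partial_r\xi=0$. Since $\xi$ is smooth, it is constant. Then (5.1) gives $u=0$, a contradiction. ∎

### Proof of Theorem D

By (2.3), the set of limit points of $B(\tau)$ as $\tau\to-\infty$ consists of shrinkers. It is connected and contains $W$. By Proposition 5.1, $B(\tau)\to W$ in $\mathcal X$.

We use induction on $d$. If $J_v\equiv0$ for some $v\ne0$, then $v$ lies in the axis of $W$ and the flow is pulled back from $v^\perp$. The induction hypothesis then applies. So assume that $J_v\not\equiv0$ for all $v\ne0$.

**Step 1. The case $\phi\in\mathcal J_{1/4}$.** The $n+2$ fields
$$\phi,\quad e^\tau J_t,\quad e^{\tau/2}J_{e_1},\ \dots,\ e^{\tau/2}J_{e_n}$$
lie in $\mathcal J_{1/4}$. By Lemma 4.3 this space has dimension at most $n+1$. So there is a nontrivial relation $c\phi+c'e^\tau J_t+e^{\tau/2}J_v=0$.

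If $c=0$, then $c'\ne0$, and $c'\partial_tF=-\nabla_vF$ in the original variables. Then $\sup|F|$ is constant in time. It is therefore zero, which is impossible.

So $c\ne0$, and the field in (2.1) vanishes for some $(x_0,T)$. The flow is self-similar about that point. Its profile is its limit at $-\infty$, namely $W$. Boundedness of the curvature forces $T>-1$. This is the conclusion of the theorem.

We now assume $\phi\notin\mathcal J_{1/4}$ and derive a contradiction.

**Step 2. The neutral mode.** Since $\|\phi\|$ is not $O(e^{\tau/3})$, Lemma 4.2 gives $\tau_*$ such that
$$\|\phi(\tau_*-j+1)\|<e^{1/3}\|\phi(\tau_*-j)\|\qquad\text{for all }j\in\mathbb N. \tag{5.3}$$
Together with the growth bound in Lemma 4.1, this gives
$$\|\phi(\tau)\|\ge ce^{\tau/3}\qquad(\tau\le\tau_*). \tag{5.4}$$

Since $\|\phi\|$ is bounded, $\phi\in\mathcal J_\gamma$ for small negative $\gamma$. Let $\tau_i\to-\infty$ and $\delta_i=\|\phi(\tau_i)\|$. By Lemma 4.3, $\phi(\tau_i+\cdot)/\delta_i$ subconverges to a nonzero solution involving only nonnegative eigenvalues. By (5.3), it involves no positive ones. So it is a fixed element of $\ker L_W$.

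Rotation invariance of $\|F\|^2$ gives $(\phi,(\Omega x)\lrcorner F)=0$ for all $\Omega\in\mathfrak{so}(n)$. So the limit is orthogonal to the forms $z_i\,e_j\lrcorner F$. Hence
$$\phi(\tau_i+\cdot)/\delta_i\to(\langle Sz,z\rangle-2\operatorname{tr}S)\,h,\qquad S\ne0. \tag{5.5}$$
In particular $d\ge1$.

The function $g(\tau)$ is smooth for very negative $\tau$, is nonnegative, and tends to $0$ at $-\infty$. We can therefore choose the $\tau_i$ so that
$$g'(\tau_i)\ge0.$$
Rotate so that $Z(\tau_i)=\{y=0\}$. By Lemma 4.3, $\varepsilon_i=g(\tau_i)^{1/2}$ is positive and Lemma 4.4 applies along a subsequence. Substituting (5.5) in (4.1) gives, for all $v\in Z$,
$$\delta_i\big(2\langle Sv,v\rangle\|h\|^2+o(1)\big)=\varepsilon_i^2\big(c_0(\langle p,v\rangle^2+2|Hv|^2)+o(1)\big).$$
Since $S\ne0$ and $(p,H)\ne0$, it follows that $\delta_i\asymp\varepsilon_i^2$ and that $S$ is a positive multiple of $pp^T+2H^2$.

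Summing over an orthonormal basis of $Z$,
$$g'(\tau_i)=2\sum_v(J_v,v\lrcorner D\phi)=\varepsilon_i\delta_i\big(8\|h\|^2\operatorname{tr}(HS)+o(1)\big).$$
Hence
$$\langle Hp,p\rangle+2\operatorname{tr}H^3\ge0. \tag{5.6}$$

**Step 3. A sign condition.** We claim that
$$\langle p,z_0\rangle+\langle Hz_0,z_0\rangle\le0\qquad\text{for all }z_0\in Z. \tag{5.7}$$
This implies $p=0$ and $H\le0$. Since $(p,H)\ne0$, it contradicts (5.6), and so it finishes the proof.

Suppose that the left side of (5.7) equals $c_1>0$ for some $z_0$. We will construct a limit flow that becomes singular earlier than the bound $|F|\le K/|t|$ allows.

Rescale $A$ about the point $(e^{-\tau_i/2}z_0,0)$. Let $B_i(s)$ be the resulting flow at time $\tau_i+s$, and $\phi_i$ its velocity. Up to gauge, $B_i(s)$ is $B(\tau_i+s)$ with the origin moved to $e^{s/2}z_0$, and $\phi_i$ is the corresponding translate of $\phi+\frac12e^{s/2}J_{z_0}$. Thus $B_i\to W$.

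Before translation, $e^{s/2}J_{z_0}/\varepsilon_i$ tends to $(e^s\langle p,z_0\rangle+e^{s/2}\langle Hz_0,z\rangle)h$. Since $\delta_i=o(\varepsilon_i)$, the last part of Lemma 4.1 gives
$$\phi_i(s)/\varepsilon_i\to\tfrac12\big(c_1e^s+e^{s/2}\langle Hz_0,z\rangle\big)h \tag{5.8}$$
in $L^2_\rho$, locally uniformly in $s$.

Fix a closed ball $\mathcal N$ about $W$ in $\mathcal X$, small enough for three properties:

* it contains no other shrinker;
* $J_t\ne0$ for each of its elements;
* Lemma 4.2 holds in it with $\gamma=\frac34$.

Let $\sigma_i$ be the first time $s\in[0,|\tau_i|]$ at which $\operatorname{dist}(B_i(s),W)$ equals the radius of $\mathcal N$. If there is none, put $\sigma_i=|\tau_i|$. Then $\sigma_i\to\infty$.

By (5.8), there is a fixed $s_*>0$ such that, for large $i$,
$$\|\phi_i(s+1)\|\ge e^{3/4}\|\phi_i(s)\| \tag{5.9}$$
on $[s_*,s_*+1]$. By Lemma 4.2, (5.9) holds on $[s_*,\sigma_i-1]$. Since $\|\phi_i\|$ is bounded, we get $\varepsilon_ie^{3\sigma_i/4}\le C$. By (5.4), $\varepsilon_i\ge\delta_i\ge ce^{\tau_i/3}$. Therefore
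$$\sigma_i\le\tfrac49|\tau_i|+C.$$

It follows that $B_i(\sigma_i+\cdot)$ subconverges to a rescaled flow $B_\infty$ defined for all $s\in\mathbb R$. It comes from a flow $A_\infty$ on $(-\infty,0)$ with $|F|\le K/|t|$. For $s\le0$ we have $B_\infty(s)\in\mathcal N$ and, by (5.9), $\|\phi_\infty(s)\|\le Ce^{3s/4}$. So $B_\infty(s)\to W$ as $s\to-\infty$.

By Lemma 4.3, the space $\mathcal J_{2/3}$ for $B_\infty$ has dimension at most $1$. Hence
$$\phi_\infty=c_\infty e^sJ_t.$$
Here $c_\infty\ne0$, because $B_\infty(0)\in\mathcal N\setminus\{W\}$ is not a shrinker.

*Suppose $c_\infty<0$.* By (5.8), the function $(\phi_i,J_t)$ is positive on any fixed interval $[0,R]$ for large $i$. It is negative on $[\sigma_i-R,\sigma_i]$. So it vanishes at times $s_i$ with $s_i\to\infty$ and $\sigma_i-s_i\to\infty$. By (5.9), $\phi_i(s_i+\cdot)\to0$, so $B_i(s_i+\cdot)$ subconverges to the static flow $W$. By (5.9) and Lemma 4.1, $\phi_i(s_i)/\|\phi_i(s_i)\|$ subconverges to a unit vector of $E_{3/4}=\mathbb Rh$. This vector is also orthogonal to $h$, which is impossible.

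*Suppose $c_\infty>0$.* In the original variables the relation reads
$$(-c_\infty-t)J_t=\tfrac12x\lrcorner F.$$
So the nonflat flow $A_\infty$ is self-similar about $(0,-c_\infty)$. Its curvature is unbounded as $t\uparrow-c_\infty<0$, contradicting $|F|\le K/|t|$.

This proves (5.7), and with it Theorem D. ∎

## 6. Nonlinear stability

By (3.2), $|F_W|^2$ is a positive combination of the squares of $(1+w)/(ar^2+b)$ and $(ar^2+b)^{-2}$, where $r=|y|$. Hence
$$|F_{W_\lambda}|=\lambda^{-2}\Phi(r/\lambda),\qquad \Phi(0)=\kappa,\qquad \Phi'<0\text{ on }(0,\infty),\qquad\Phi(\infty)=0. \tag{6.1}$$

Let $\mathcal M\subset\mathcal Y$ consist of the flat connection and all cylinders of scale at least $1$. This set is compact.

The only shrinkers in $\mathcal M$ are the flat connection and $W$. Indeed, a cylinder of scale $\lambda$ with axis through $x_0$ has $\phi=(1-\lambda^2)J_t-\frac12J_{x_0}$. This vanishes only if $\lambda=1$ and the axis contains the origin.

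For a nonflat connection $A$ on $M$, define its curvature scale
$$\ell=\big(\kappa/\sup|F|\big)^{1/2}.$$
Let $A^x\in\mathcal Y$ be the pull-back of $A$ by $v\mapsto\exp_x(\ell v)$. Put
$$e(A)=\sup_{x\in M}\operatorname{dist}(A^x,\mathcal M)+\ell,$$
omitting the last term if $M=\mathbb R^n$. Along a flow, $e$ is continuous and $\ell$ is locally Lipschitz.

**Lemma 6.1.** *For each $\eta>0$ there is $\varepsilon>0$ such that $|(\ell^2)'+1|\le\eta$ at almost every time at which $e(A(t))\le\varepsilon$.*

*Proof.* Suppose $e(A_i)\to0$ and $|F_{A_i}|(x_i)/\sup|F_{A_i}|\to1$. Every limit of $A_i^{x_i}$ lies in $\mathcal M$ and has $|F|(0)=\kappa$. By (6.1) it is $W$.

The value of $\partial_t|F|$ is determined by finitely many derivatives of the connection and the metric. Hence $\ell^4\partial_t|F|(x_i)\to\kappa$. So for small $e$, the quantity $\ell^4\partial_t|F|$ is close to $\kappa$ at all nearly maximal points of $|F|$. The same then holds almost everywhere for $\ell^4(\sup|F|)'=-\kappa(\ell^2)'$. ∎

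**Lemma 6.2.** *There is $\varepsilon_0>0$ with the following property. Let $A_i$ be flows with $e\le\varepsilon_0$ on $[0,t_i]$. Suppose that either*

* *(a) $t_i/\ell(A_i(t_i))^2\to\infty$, or*
* *(b) $e(A_i(0))\to0$.*

*Then $e(A_i(t_i))\to0$.*

*Proof.* Take $\varepsilon_0$ small enough that Lemma 6.1 holds with some $\eta\le\frac12$. We may let $\eta\to0$ as $\varepsilon_0\to0$. On closed $M$ the $t_i$ are bounded, so in both cases $\ell(A_i(t_i))\to0$.

Choose any points $x_i$. Rescale parabolically about $x_i$ and shift time, so that $t_i$ becomes $-1$ and $\ell=1$ at that time. By Lemma 6.1,
$$(1-\eta)|t|\le\ell^2(t)\le(1+\eta)|t|.$$
In particular $|F|\le2\kappa/|t|$. We must show that the slices at $t=-1$ subconverge to an element of $\mathcal M$. They satisfy $|F|\le\kappa$, so it suffices to show that the limit is flat or a cylinder.

*Case (a).* A subsequence converges to an ancient flow on $\mathbb R^n$. Its rescaled flow takes values in the set $\mathcal X$ for $K=2\kappa$, which does not depend on $\varepsilon_0$. Let $\Sigma$ be a limit point of the rescaled flow at $-\infty$.

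Then $\Sigma$ is a shrinker. Some dilate of $\Sigma$, by a factor whose square lies in $[1-\eta,1+\eta]$, is within $\varepsilon_0$ of $\mathcal M$. As $\varepsilon_0\to0$, shrinkers in $\mathcal X$ with this property accumulate only at shrinkers in $\mathcal M$. By Proposition 5.1, we can therefore fix $\varepsilon_0$ so that $\Sigma$ must be flat or $W$.

If $\Sigma$ is flat, the ancient flow is flat by (2.3). If $\Sigma=W$, it is a shrinking cylinder by Theorem D.

*Case (b).* By case (a), we may assume that the rescaled time intervals have bounded length. Since $e(A_i(0))\to0$, each $\nabla^jF$ is uniformly bounded at the initial time for large $i$. By (F1), a subsequence converges to a flow on $\mathbb R^n\times[t_0,-1]$ with all $\nabla^jF$ bounded. Its initial slice is flat or a cylinder.

In the flat case, all $J_v$ vanish initially. In the cylinder case, a field of the form (2.1) vanishes initially. These fields solve $\mathcal Hu=0$ and grow at most linearly, so they vanish at all times. The limit is therefore flat or a shrinking cylinder. ∎

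**Proposition 6.3.** *For each $\varepsilon\in(0,\varepsilon_0]$ there is $\varepsilon'>0$ such that, if $e(A(0))<\varepsilon'$, then $e<\varepsilon$ on $[0,T)$ and the flow has Weinkove blow-up. Conversely, Weinkove blow-up implies $e(A(t))\to0$ as $t\to T$.*

*Proof.* If no $\varepsilon'$ ensured $e<\varepsilon$, we could apply Lemma 6.2(b) at the first times at which $e=\varepsilon$, and get a contradiction.

By Lemma 6.1, $(\ell^2)'\le-\frac12$, so $T\le2\ell(0)^2$. By (F1), $\ell\to0$ as $t\to T$. Lemma 6.2(a) now gives $e(A(t))\to0$. Lemma 6.1 then gives $\ell^2/(T-t)\to1$. These two statements yield the two conditions in the definition of Weinkove blow-up. The converse is immediate from that definition. ∎

### Proof of Theorem A

**Openness.** Let $A(0)\in\mathcal U$, and choose $t_1\in(0,T)$ with $e(A(t_1))<\varepsilon'$. By (F2), the same inequality holds for all $C^0$-nearby initial data. These data lie in $\mathcal U$ by Proposition 6.3.

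For all of them, Lemma 6.1 gives $t_1<T\le t_1+2\ell(t_1)^2$. We may take $t_1$ arbitrarily close to the blow-up time of $A$. Hence $T$ is continuous.

**Density.** Let $f$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $R\ge1$ define a compactly supported connection on $\mathbb R^n$ by
$$\Gamma_R=f(|x|/R)\,\frac{\iota(y\,dy^T-dy\,y^T)}{a|y|^2+b(1+|z|^2/R)}.$$
Let $R\to\infty$, and let $x_R=(y_R,z_R)$ be any points. After passing to a subsequence there are two possibilities.

* The denominator at $x_R$ tends to infinity. Then $\Gamma_R(x_R+\cdot)\to0$ locally smoothly.
* The denominator stays bounded. Then $y_R$ is bounded and $|z_R|=O(\sqrt R)$. The cutoff equals $1$ near $x_R$, and $\Gamma_R(x_R+\cdot)$ subconverges to a cylinder of scale at least $1$.

For $x_R=0$ the limit is $W$. Hence $\sup|F_{\Gamma_R}|\to\kappa$ and $e(\Gamma_R)\to0$.

Now let $A_0$ be any smooth connection on $P$. Fix normal coordinates and a trivialization near a point. Let $A_R$ be the sum of $A_0$ and the pull-back of $\Gamma_R$ by $x\mapsto x/\ell_R$. Then
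$$\|A_R-A_0\|_{W^{1,q}}\le C(R)\,\ell_R^{\,n/q-2}.$$
Choose $\ell_R$ so small that this tends to $0$ and $R\ell_R\to0$. At scale $\ell_R$ the metric becomes Euclidean and $A_0$ becomes flat, uniformly with all derivatives. Hence $e(A_R)\to0$. By Proposition 6.3, $A_R\in\mathcal U$ for large $R$, and its blow-up time tends to $0$.

**Tangent flows.** By the main theorem of [We], every sequence of blow-ups centred at a singular point of a Type I flow subconverges to a nonflat shrinking soliton. Its slice at $t=-1$ is a shrinker in $\mathcal M$, so it is $W$. ∎

### Proof of Theorem B

The flow starting at $W$ has $e\equiv0$. By (F2) and Proposition 6.3, all uniformly nearby data have Weinkove blow-up. Moreover, $e$ is as small as we like on $[\frac12,T)$.

Now let $n=k$, and put
$$\Omega(t)=\{x:\ell^2|F|(x,t)\ge\kappa/2\}.$$
This set is closed and nonempty.

*The sets $\Omega(t)$ decrease for $t\ge\frac12$.* By (6.1), a cylinder of scale $\lambda\ge1$ evolves with
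$$\partial_t\log|F|=\lambda^{-2}\Big(1+\frac{r\,\Phi'(r/\lambda)}{2\lambda\,\Phi(r/\lambda)}\Big).$$
At points where $|F|=\kappa/2$, this is at most $1-2c$ for a fixed $c>0$. So if $e$ is small, $\ell^2\partial_t\log|F|\le1-c$ wherever $\ell^2|F|=\kappa/2$. By Lemma 6.1, $\ell^2|F|$ is strictly decreasing in time near such points. Hence no point can enter $\Omega(t)$.

*They shrink to one point.* Choose $R$ so that, for every element of $\mathcal M$, the set $\{|F|\ge\kappa/4\}$ has diameter less than $R$. By (F2), $\operatorname{diam}\Omega(\frac12)\le R\ell(\frac12)$.

Suppose $\operatorname{diam}\Omega(t)\le R\ell(t)$, and let $t'>t$ satisfy $\ell(t')\ge\ell(t)/2$. Then $\operatorname{diam}\Omega(t')\le2R\ell(t')$. Closeness to $\mathcal M$ on a rescaled ball of radius $2R$ improves this to $\operatorname{diam}\Omega(t')\le R\ell(t')$. By induction this bound holds up to time $T$. Hence $\bigcap_t\Omega(t)$ is a single point $x_*$, and $x_*$ is singular.

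*Convergence and uniqueness of the singular point.* Let $x$ be any singular point. Point selection gives $(x_j,t_j)\to(x,T)$ and $r_j\to0$ such that $|F|(x_j,t_j)=r_j^{-2}$, and $|F|\le4r_j^{-2}$ on the backward parabolic ball of radius $r_j$.

By (F1), the flow rescaled about $(x_j,t_j+r_j^2)$ has $\|F\|\ge c>0$ at time $t_j$. By (2.3), the same holds at all earlier times. Letting $j\to\infty$, the flow rescaled about $(x,T)$ has $\|F\|\ge c$ at all times.

By (2.3), its limit points as $t\to T$ are nonflat shrinkers. They lie in $\mathcal M$, so the rescaled flow converges to $W$. In particular $x\in\Omega(t)$ for all $t$ near $T$, and so $x=x_*$. ∎
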